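\documentclass[letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ISA}{\mathrm{ISA}}
\newcommand{\Occ}{\mathrm{Occ}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\suc}{\mathrm{succ}}
\newcommand{\bin}{\mathrm{bin}}
\newcommand{\Ti}{T^{\infty}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Cs}{\mathsf{C}}

\title{Faster Suffix Array Queries in Optimal Compressed Space\\
and a Logarithmic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A text of length $n$, alphabet size $\sigma$, and substring complexity $\delta$
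fits in $\Oh(\delta\Lambda)$ words, where
$\Lambda=\log(2+\frac{n\log\sigma}{\delta\log n})$, and this bound is optimal.
Kempa and Kociumaka (FOCS 2023) showed that the same space supports suffix array
(SA) and inverse suffix array (ISA) queries in $\Oh(\log^{4+\epsilon}n)$ time.
With a polylogarithmic factor more space, the optimal time is
$\Theta(\log n/\log\log n)$.

We reduce the query time in optimal space to
$\Oh(\Lambda^2\log^{\epsilon}n)\subseteq\Oh(\log^{2+\epsilon}n)$, keeping the
deterministic $\Oh(\delta\log^7 n)$-time construction from the LZ77 parsing. Any
exponent below $2$ would improve Chazelle's 1988 bound for weighted range
counting in linear space.

We also prove that optimal time and optimal space cannot be achieved together. A
deterministic structure of $\Oh(\delta\log n)$ words needs $\Omega(\log n)$ time
for SA, ISA, and even random access queries on binary texts. The same proof
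shows that $\Oh(\log n)$ is the optimal deterministic random access time for a
grammar of size $g$ stored in $\Oh(g)$ words.
\end{abstract}

\section{Introduction}\label{sec:intro}

Genome collections and version histories are highly repetitive, and a
\emph{compressed index} answers queries about such a text in space close to its
compressed size. The standard benchmark for this size is the substring
complexity $\delta$. Put $\Lambda=\log(2+\frac{n\log\sigma}{\delta\log n})$.
Kociumaka, Navarro, and Prezza~\cite{KNP23} proved that $\Theta(\delta\Lambda)$
words are sufficient, and in the worst case necessary, to store a text
$T\in[0\dd\sigma)^n$. This amount is called \emph{$\delta$-optimal space}.

Many string algorithms access the text through its suffix array $\SA$ and the
inverse $\ISA$. Two bounds are known for these queries.
\begin{itemize}
\item In $\delta$-optimal space, the $\delta$-SA of Kempa and
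Kociumaka~\cite{KK23} answers both in $\Oh(\log^{4+\epsilon}n)$ time. It is
built from the LZ77 parsing in $\Oh(\delta\log^7n)$ time.
\item In $\delta\log^{\Oh(1)}n$ space, both need $\Omega(\log n/\log\log n)$
time, and a variant of the $r$-index~\cite{GNP20} attains this in
$\Oh(\delta\log^{4+\epsilon}n)$ space~\cite{KK26a}.
\end{itemize}
This leaves the following question.
\begin{center}
\emph{How fast can suffix array queries be in $\delta$-optimal space?\\
Can the optimal time and the optimal space be achieved together?}
\end{center}

\paragraph{Our Results}
First, we lower the exponent in the query time of~\cite{KK23} from $4$ to $2$,
with no loss in space or construction time.

\begin{theorem}\label{th:main}
Let $\epsilon\in(0,1)$ be a constant. Given the LZ77 parsing of
$T\in[0\dd\sigma)^n$ and an integer $s\in[1\dd\Lambda]$, one can
deterministically build, in $\Oh(\delta\log^7n)$ time, a data structure of size
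$\Oh(s\cdot\delta\Lambda)$ that answers $\SA$ and $\ISA$ queries in
$\Oh(\frac1s\Lambda^2\log^\epsilon n)$ worst-case time. For $s=1$, the space is
$\delta$-optimal and the time is $\Oh(\log^{2+\epsilon}n)$.
\end{theorem}

For $\Lambda=\Oh(1)$, the time is $\Oh(\log^\epsilon n)$, as in the compressed
suffix array~\cite{GV05} over a constant alphabet. Second, we answer the second
question negatively. Let $g$ be the size of the smallest grammar generating $T$.

\begin{theorem}\label{th:lower}
Let $\rho\ge1$. In the cell-probe model with $\Oh(\log n)$-bit cells, consider a
deterministic data structure of $\Oh(\rho\cdot(\delta\log n+g))$ cells for $\SA$,
$\ISA$, or random access queries on binary texts. Its worst-case query time is
$\Omega(\log n/\log(2\rho))$.
\end{theorem}

Thus $\delta$-optimal space forces $\Omega(\log n)$ time. It also follows that
the $\Oh(\log n)$-time, $\Oh(g)$-space random access of Bille et
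al.~\cite{BLRSSW15} is optimal among deterministic structures. Duyster and
Kociumaka~\cite{DK26} list the existence of a faster one as the main open problem
on grammar-compressed random access. Their lower bound, like the earlier one of
Verbin and Yu~\cite{VY13}, gives $\Omega(\log n/\log\log n)$ in this space.

We do not close the gap between $\log n$ and $\log^{2+\epsilon}n$. Our third
result shows what closing it from above would require.

\begin{theorem}\label{th:reduction}
Suppose that $\SA$ queries, or $\ISA$ queries, on binary texts can be answered in
time $t(n)$ using $\Oh(\delta\log n)$ words, where $t$ is nondecreasing. Then $m$
points of $[1\dd m]^2$ with $\Oh(\log m)$-bit nonnegative weights can be stored in
$\Oh(m)$ words so that the total weight in any axis-parallel rectangle is found
in $\Oh(t(m^{\Oh(1)})+\log\log m)$ time.
\end{theorem}

To our knowledge, the best time for the latter problem is still Chazelle's
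$\Oh(\log^{2+\epsilon}m)$~\cite{Cha88}. Theorem~\ref{th:main} matches it.

\paragraph{Related Work}
The closest work is~\cite{KK23}. From it we take the strategy of refining a
suffix array interval by weighted range queries, the covers and compressed
synchronizing sets, and the ordering of periodic suffixes. Nishimoto and
Tabei~\cite{NT24} gave a dynamic index in expected $\delta$-optimal space with
$\Oh(\log^7n)$-time SA queries; they also mention an $\Oh(\log^4n)$ bound for ISA.
In $\Oh(n\log\sigma)$ bits, ISA queries have recently been
accelerated~\cite{Tha26} and now take constant time~\cite{KK26b}.

Our range structure combines wavelet matrices~\cite{CNO15}, sampled sums and ball
inheritance~\cite{Cha88,CLP11}, Gilbert--Moore codes~\cite{GM59}, and overlapping
blocks as in range majority structures~\cite{DHMNS13}. Telescoping the costs of
biased searches is classical; see, e.g.,~\cite{BLRSSW15}. Our lower bound uses
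cell sampling~\cite{Sie04,PTW10,Lar12} and expander walks~\cite{HLW06}. Encodings
of unweighted point sets as texts appear in~\cite{CHSTV15,KK26a}.

\paragraph{Organization of the Paper}
Section~\ref{sec:prelim} fixes the notation and states the imported results, and
Section~\ref{sec:overview} outlines the proofs. Section~\ref{sec:range} develops
the range structure, which Section~\ref{sec:sa} uses to prove
Theorem~\ref{th:main}. Section~\ref{sec:lower} proves Theorems~\ref{th:lower}
and~\ref{th:reduction}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic definitions}
We write $[i\dd j]$, $[i\dd j)$, and $(i\dd j]$ for integer intervals, $\prec$ for
the lexicographic order, and $\per(S)$ for the shortest period of $S$. By the
\emph{periodicity lemma}, if $S$ has periods $p,p'$ with $p+p'\le|S|$, then it has
period $\gcd(p,p')$. Throughout, $T\in[0\dd\sigma)^n$ with
$2\le\sigma\le n^{\Oh(1)}$. Let $\Ti[i]=T[1+(i-1)\bmod n]$ for $i\in\mathbb Z$, and
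let $\Occ(Y)=\{j\in[1\dd n]:\Ti[j\dd j+|Y|)=Y\}$.

\paragraph{Suffix array}
The $i$th smallest suffix of $T$ starts at $\SA[i]$, and $\ISA$ is the inverse
permutation. A random access query returns $T[j]$. An LCE query returns the length
of the longest common prefix of two suffixes, or of the longest common suffix of
two prefixes.

\paragraph{Substring complexity}
Let $\mathsf d_\ell$ be the number of distinct length-$\ell$ substrings of $T$. Then
$\delta=\max_\ell \mathsf d_\ell/\ell$. We put $\mu=\delta\Lambda$. Note that
$\mu=\Omega(\log n)$ and $\log(n/\delta)\le\Lambda+\log\log n$.

\paragraph{Lempel--Ziv compression}
An \emph{LZ77-like parsing} cuts a string into phrases, each of which is a single
symbol or has an earlier occurrence. The LZ77 parsing is the greedy one. Its size
$z$ satisfies $\delta\le z=\Oh(\mu)$~\cite{KNP23}. The algorithms in the next three
propositions are deterministic.

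\begin{proposition}[{\cite[Theorems 6.7, 6.11, 6.12, 6.21]{KK20}, \cite[Section 2]{KK23}}]\label{pr:index}
Given an LZ77-like parsing of a length-$n$ string with $z'$ phrases, one can build
its LZ77 parsing and the following index in $\Oh(z'\log^4n)$ time. For any fragment
$Y$, the index returns in $\Oh(\log^3n)$ time the leftmost and the rightmost
occurrence of $Y$, the number of occurrences, and $\per(Y)$ if $\per(Y)\le|Y|/2$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 1.1 and Section 5.4]{KK23}}]\label{pr:old}
From the LZ77 parsing of $T$, one can build in $\Oh(\delta\log^7n)$ time a structure
answering random access and LCE queries in $\Oh(\log n)$ time and $\SA$ queries in
$\Oh(\log^5n)$ time.
\end{proposition}

\paragraph{Synchronizing sets and covers}
For $k\ge4$, let $\tau_k=\lfloor2^k/3\rfloor$ and
\[\Rs_k=\{j\in[1\dd n-3\tau_k+2]:9\cdot\per(T[j\dd j+3\tau_k-1))\le2^k\}.\]
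For an integer $p$, the condition $9p\le2^k$ is equivalent to $p\le\tau_k/3$.
Distinct maximal intervals of $\Rs_k$ are at least $2\tau_k$
apart~\cite[Section 8.2]{KK23}. A set $\Ss\subseteq[1\dd n-2\tau_k+1]$ is
\emph{$\tau_k$-synchronizing}~\cite{KK19} if two conditions hold. First, whether
$j\in\Ss$ depends only on $T[j\dd j+2\tau_k)$. Second, for $j\le n-3\tau_k+2$, we
have $\Ss\cap[j\dd j+\tau_k)=\emptyset$ exactly when $j\in\Rs_k$.

An \emph{$\ell$-cover} is a set containing the last $\min(\ell,n)$ positions of $T$
and all positions in the leftmost occurrences of substrings of length at most
$\ell$. We write $\|\Cs\|$ for the number of maximal intervals of a set $\Cs$.

\begin{proposition}[{\cite[Sections 4, 5.4.3, 8.2.1]{KK23}}]\label{pr:cover}
There are $\ell$-covers $\Cs(\ell)$, ascending in $\ell$, with
$|\Cs(\ell)|\le\mathsf d_{8\ell}+8\ell$ and
$\|\Cs(\ell)\|\le\mathsf d_{8\ell}/\ell+8$. The intervals of each can be computed
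in $\Oh(z\log^4n)$ time. For every integer constant $c\ge1$:
\begin{enumerate}
\item $\sum_{k\ge0}\mathsf d_{c2^k}/2^k=\Oh(\mu)$;
\item there are $\tau_k$-synchronizing sets, for $k\in[4\dd\lceil\log n\rceil)$,
whose intersections with $\Cs(c\tau_k)$ have total size $\Oh(\mu)$ and can be
computed from the LZ77 parsing in $\Oh(\delta\log^7n)$ time.
\end{enumerate}
\end{proposition}

\paragraph{Model of computation}
We work on the word RAM with words of at least $\log n$ bits and count space in
words. A bit vector of length $m$ supports rank and select in constant time using
$\Oh(m)$ bits and $\Oh(1)$ words. Predecessor search~\cite{Wil83} and weighted
ancestor queries~\cite{FM96} on $m$ items with $\Oh(\log n)$-bit keys take
$\Oh(\log\log n)$ time in $\Oh(m)$ space. With deterministic
dictionaries~\cite{HMP01}, they are built in $\Oh(m\log^2n)$ time.

\section{Technical Overview}\label{sec:overview}

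\paragraph{The Upper Bound}
A query in~\cite{KK23} shrinks a suffix array interval in $\Oh(\log n)$ steps, each
costing $\Oh(\log^{3+\epsilon}n)$. We make the cost of a step depend on its
progress. Shrinking an interval of size $W$ to one of size $W'$ will take
$\Oh((1+\log\frac W{W'})\log^{1+\epsilon}n)$ time, and these costs telescope.

Two ingredients are needed. The first is a linear-space range structure with this
biased query time. The second is a refinement procedure in which every step is one
range query, and the weights of the range and of the answer are tied to the sizes
of consecutive intervals. To obtain it, we end each known prefix at a fixed
distance from a synchronizing position, not from the start of the suffix. A
periodic prefix is crossed in a single jump, whatever its length.

\paragraph{The Lower Bound}
We build a grammar whose root-to-leaf paths are walks in an expander. Each rule can
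shift its child by a secret $\Theta(\log n)$-bit amount, so a query depends on a sum
of secrets along a walk. Expansion implies that even an $n^{-\Omega(1)}$ fraction of
the queries carries a constant fraction of all the secret information. If queries
took $o(\log n)$ time, a small sample of the memory would answer that many of them.

\section{Biased Weighted Range Queries}\label{sec:range}

A \emph{table} is a sequence of $m\le n^{\Oh(1)}$ \emph{entries}. Each has a
\emph{label} in $[0\dd m)$ and a positive integer \emph{weight} bounded by
$n^{\Oh(1)}$. A \emph{range} $I$ is a set of consecutive entries. Let $W(I)$ be its
total weight. Let $W_y(I)$ and $W_{<y}(I)$ be the total weights of its entries with
label equal to $y$ and smaller than $y$, respectively. A query specifies $I$ and a
\emph{target} label $y$ in one of two ways.
\begin{description}
\item[Rank:] We are given an entry of $I$, and $y$ is its label.
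\item[Select:] We are given $r\in[1\dd W(I)]$, and
$W_{<y}(I)<r\le W_{<y}(I)+W_y(I)$.
\end{description}
Both queries return $W_{<y}(I)$, $W_y(I)$, and an entry of $I$ with label $y$. We
abbreviate $W=W(I)$ and $W'=W_y(I)$. Fix positive integers $b=\Oh(\log n)$ and $s$,
and let
\[N=2^b,\qquad B=\lceil\log^{\epsilon/3}n\rceil,\qquad \Gamma=\lceil b/s\rceil B.\]

\subsection{Wavelet Matrices}

Suppose that each entry of a table $A_0$ also has a $d$-bit \emph{key}, where
$d=\Oh(\log n)$. Obtain $A_{\ell+1}$ from $A_\ell$ by stably sorting on the
$(\ell+1)$th most significant key bit. For a range $I$ and a bit string $\alpha$, the
entries of $I$ whose keys begin with $\alpha$ form a range $I_\alpha$ of
$A_{|\alpha|}$, and they appear there in their original order.

\begin{lemma}\label{lm:matrix}
Assume that any weight in $A_0$ can be read in $\Oh(B)$ time. With $\Oh(dsm)$ bits
and $\Oh(d)$ words, one can compute:
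\begin{enumerate}
\item[(a)] $I_{\alpha0}$ and $I_{\alpha1}$ from $I_\alpha$, and the position in
$A_{\ell+1}$ of an entry of $A_\ell$, in $\Oh(1)$ time;
\item[(b)] the position in $A_0$ of an entry of $A_\ell$, in $\Oh(B)$ time;
\item[(c)] the weight of a range of $A_\ell$, provided that it is at most $N$, in
$\Oh(\Gamma)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Store the $(\ell+1)$th key bits, in the order of $A_\ell$, as a bit vector with
rank support.

(b) Let $\gamma\le d$ be a power of $B$, and let $\ell\le d$ be a positive multiple of
$\gamma$. The list $A_\ell$ is $A_{\ell-\gamma}$ stably sorted by a $\gamma$-bit value
$v$. Hence the numbers $vm+(\text{position in }A_{\ell-\gamma})$ increase along
$A_\ell$ and are at most $2^\gamma m$. Store their $\gamma$ low bits explicitly and the
differences of their high parts in unary. This takes $\Oh(\gamma m)$ bits and allows a
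constant-time jump from $A_\ell$ to $A_{\ell-\gamma}$. There are $\Oh(1)$ values of
$\gamma$, so the total is $\Oh(dm)$ bits. Clearing the base-$B$ digits of $\ell$, least
significant first, reaches $A_0$ in $\Oh(B)$ jumps.

(c) In every $A_\ell$, store every $\lceil b/s\rceil$th prefix sum of the weights
modulo $2N$. This takes $\Oh(sm)$ bits per list. Any prefix sum modulo $2N$ follows
from one sample and at most $\lceil b/s\rceil$ weights, read using (b). A weight that
is at most $N$ is determined by its residue.
\end{proof}

Suppose that $W(I_\alpha)\le N$ and that, within $I$, the key is a nondecreasing
function of the label. If the key of the target begins with $\alpha$, we can
\emph{descend} by one bit in $\Oh(\Gamma)$ time. A rank query follows its given entry.
A select query compares the remaining part of $r$ with $W(I_{\alpha0})$. Both maintain
the weight of the entries passed over for having smaller keys.

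\subsection{Queries with a Bounded Weight Ratio}

\begin{lemma}\label{lm:gadget}
Let $\theta\le n^{\Oh(1)}$ be a positive integer. Under the assumption and within the
space of Lemma~\ref{lm:matrix}, there is a structure $\mathcal G(\theta,d)$ that, given
a query with $W\le\min(\theta,N)$, answers it or reports failure in $\Oh(d\Gamma)$ time.
It does not fail if $W'\ge4\theta/2^d$.
\end{lemma}
\begin{proof}
Let $P(u)$ be the weight of the first $u$ entries. Block $t$ consists of the entries
$u$ with $t\theta\le P(u-1)$ and $P(u)\le(t+2)\theta$. Each block has weight at most
$2\theta$, and blocks whose indices have equal parity are disjoint. A range of weight at
most $\theta$ starting at $u$ lies in block $\lfloor P(u-1)/\theta\rfloor$. We store the
parity of this index for each $u$.

In a block $F$, give the entries with label $y$ the key
\[\Big\lfloor\big(W_{<y}(F)+\tfrac12W_y(F)\big)\cdot\tfrac{2^d}{2\theta}\Big\rfloor.\]
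It is nondecreasing in $y$. The value in parentheses differs by more than
$\frac12W_y(F)$ from that of any other label present in $F$. So if
$W_y(F)\ge4\theta/2^d$, no other label of $F$ has the same key. For each parity, apply
Lemma~\ref{lm:matrix} to the whole table, with key $0$ for the entries outside the
blocks. Also mark each entry whose key belongs to only one label of its block.

A query picks the parity and descends $d$ times. If the entries it reaches are marked,
they are exactly the entries of $I$ with the target label, and we have the answer.
Otherwise it reports failure. Since $W_y(F)\ge W'$, the claim follows.
\end{proof}

\subsection{General Queries}

Let $\Phi(x)=\log x$ for $1\le x\le N$, and $\Phi(x)=2b$ for $x>N$. This function is
nondecreasing.

\begin{proposition}\label{pr:range}
Let $\mathcal F$ be a family of ranges of weight greater than $N$, and let
$m'=\log n\cdot(1+\frac1N\sum_{I\in\mathcal F}W(I))$. In $\Oh((m+m')\log^2n)$ time one
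can build a structure of size $\Oh(sm+m')$ that answers every query with $W\le N$ or
$I\in\mathcal F$ in time
\[\Oh\big((1+\Phi(W)-\Phi(W'))\cdot B\Gamma\big).\]
\end{proposition}
\begin{proof}
Let $\mathcal H$ consist of $b$ and the powers of $B$ below $b$, so that
$|\mathcal H|=\Oh(1)$. Let $D=\lceil\log m\rceil$.

\emph{Components.} Besides the table and its prefix sums, we store the following.
\begin{enumerate}
\item The structures $\mathcal G(2^{hi},2h+2)$ for $h\in\mathcal H$ and
$i\in[1\dd\lceil b/h\rceil]$.
\item The structure of Lemma~\ref{lm:matrix} whose keys are the $D$-bit labels. For each
of its lists $A_\ell$ with $b\mid\ell$, we also store $\mathcal G(N,b+2)$ for the table
$A_\ell$. The latter reads weights through Lemma~\ref{lm:matrix}(b).
\item The \emph{frontier} of each $I\in\mathcal F$. It consists of the prefix-minimal
strings $\alpha$ such that $I_\alpha\ne\emptyset$ and either $W(I_\alpha)\le N$ or
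$|\alpha|=D$. With $\alpha$ we keep $I_\alpha$, its weight, and the weight of the entries
of $I$ with smaller labels. Predecessor structures find $\alpha$ from a label or from
$r$, and a dictionary finds the frontier from $I$.
\end{enumerate}
The key lengths in the first two components sum to $\Oh(\log n)$, so these take
$\Oh(sm+\log n)$ words. At most $W(I)/N$ strings $\alpha$ of each length have
$W(I_\alpha)>N$, so the frontiers take $\Oh(m')$ words.

\emph{Implementation of queries.} Suppose that $W\le N$. We try the values
$h\in\mathcal H$ in increasing order. For each, we query $\mathcal G(2^{hi},2h+2)$ with
the smallest $i\ge1$ such that $W\le2^{hi}$. If $h\ge\log(W/W')$, then
$W'\ge2^{h(i-1)}/2^h=4\cdot2^{hi}/2^{2h+2}$, so the attempt succeeds. In particular,
$h=b$ succeeds. The first successful $h$ is thus at most $B(1+\log(W/W'))$, and the time
is $\Oh(h\Gamma)$.

Suppose that $I\in\mathcal F$. We find the frontier string $\alpha$ that is a prefix of
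the target. If $|\alpha|=D$, we have the answer in $\Oh(B+\log\log n)=\Oh(B)$ time.
Otherwise $W'\le W(I_\alpha)\le N$, so $\Phi(W)-\Phi(W')\ge b$, and we may spend
$\Oh(b\Gamma)$ time. A rank query first locates its entry among the at most $N$ entries of
$I_\alpha$, by binary search with Lemma~\ref{lm:matrix}(b). We then descend fewer than $b$
times, until $|\alpha|=D$ or $b\mid|\alpha|$. In the latter case $\mathcal G(N,b+2)$
finishes the query. It cannot fail, since $4N/2^{b+2}=1$.

\emph{Construction algorithm.} Each of the $\Oh(\log n)$ lists and key sequences is
computed by sorting. With the prefix sums of the lists kept temporarily, each frontier is
found by a top-down traversal.
\end{proof}

\section{Faster SA and ISA Queries in Optimal Compressed Space}\label{sec:sa}

We assume that $n$ is large and that $T[n]$ occurs only once in $T$. Appending a new
smallest symbol ensures this; it shifts all ranks by one and changes $\delta$ and $z$ by at
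most one. Suffixes then compare like the strings $\Ti[j\dd j+n)$, and a substring of $\Ti$
containing $T[n]$ has a single occurrence. Set
\[b=\lceil\log(n\log^2n/z)\rceil,\qquad N=2^b,\qquad
\kappa=\min(b,\lceil\log n\rceil-1).\]
Then $\kappa\le b=\Oh(\Lambda+\log\log n)$. A \emph{level} is an integer
$k\in[4\dd\lfloor\log 5n\rfloor]$.

\subsection{Preliminaries}

\paragraph{Covers}
Let $\Cs_k=\Cs(2^{k+3})$ for $k\le\kappa$, and $\Cs_k=[1\dd n]$ for $k>\kappa$. These sets
are ascending. Proposition~\ref{pr:cover} and $n/2^\kappa\le\max(2,z)$ give
\begin{equation}\label{eq:cover}
\textstyle\sum_k\big(\|\Cs_k\|+|\Cs_k|/2^k\big)=\Oh(\mu).
\end{equation}
We use the following \emph{cover property}. If $Y$ is a substring of $\Ti$ with
$|Y|\le2^{k+3}$, then all positions of its occurrence at $\min\Occ(Y)$, taken modulo $n$,
lie in $\Cs_k$. Indeed, an occurrence that wraps around uses only the first and last
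$2^{k+3}$ positions of $T$, and these are in $\Cs_k$.

\begin{lemma}\label{lm:sync}
There are $\tau_k$-synchronizing sets $\Ss_k$, for $k\in[4\dd\kappa]$, such that the sets
$\Ss_k\cap\Cs_{k+1}$ have total size $\Oh(\mu)$ and can be computed in
$\Oh(\delta\log^7n)$ time.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{pr:cover} with $c=64$. As $64\tau_k\ge2^{k+4}$, this handles all
$k<\kappa$. It also handles $k=\kappa$ if $2^\kappa\ge n/2$. Otherwise $2^\kappa=N<n/2$, and
we need all of $\Ss_\kappa$ to be small.

For each $i\in[0\dd\lceil n/N\rceil)$, append to $T$ a tag followed by
$P_i=T(iN\dd\min(n,iN+2N)]$. The tag is $i$ written in binary between two delimiters, using
three new symbols. Call the result $T^+$. There are $\Oh(z/\log^2n)=\Oh(\delta/\log n)$ tags
of length $\Oh(\log n)$, and every new substring overlaps a tag. So
$\delta\le\delta(T^+)=\Oh(\delta)$ and $|T^+|=\Oh(n)$. Moreover, $T^+$ has an LZ77-like
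parsing of size $z+\Oh(\delta)$.

Apply Propositions~\ref{pr:index} and~\ref{pr:cover} to $T^+$. Let $\Ss_\kappa$ be its
$\tau_\kappa$-synchronizing set restricted to $[1\dd n-2\tau_\kappa+1]$. This set is
synchronizing for $T$. Each $P_i$ with its tag occurs once in $T^+$ and has length at most
$3N\le64\tau_\kappa$, so it lies inside the cover. Each length-$2\tau_\kappa$ fragment of $T$
is copied into some $P_i$. Hence $\Ss_\kappa$ can be read off the $\Oh(\mu)$ positions
computed for $T^+$.
\end{proof}

Let $\suc_k(j)=\min((\Ss_k\cup\{n\})\cap[j\dd n])$. The string $\Ti[j\dd j+2^k)$ determines
whether $j\in\Rs_k$. If $j\notin\Rs_k$, it also determines $\suc_k(j)-j$, which is less than
$2^k$. This is trivial if the string contains $T[n]$. Otherwise it follows from the two
conditions on $\Ss_k$.

\paragraph{Runs}
A \emph{run} is a fragment $T[f_0\dd f)$ with shortest period $p\le(f-f_0)/2$ that cannot be
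extended with this period. Note that $f\le n$. Fix one representative among the rotations of
each primitive string. The \emph{root} $H$ of the run is the representative of
$T[f_0\dd f_0+p)$. Let $T[\bar f-p\dd\bar f)$ be the last occurrence of $H$ in the run. The
\emph{span} of the run is $\bar f-f_0$. Its \emph{sign} is $-$ if
$\Ti[\bar f\dd\bar f+p)\prec H$, and $+$ otherwise; these two strings are never equal.

For $j\in\Rs_k$, the fragment $T[j\dd j+3\tau_k-1)$ extends to a run with the same shortest
period, the \emph{level-$k$ run} of $j$. By the periodicity lemma, this run is the same
throughout a maximal interval of $\Rs_k$. We let $a\in[j\dd j+p)$ be the position where its
root occurs.

\subsection{The Refinement Steps}

\begin{definition}\label{def:schedule}
The \emph{schedule} of $j\in[1\dd n]$ is the following sequence of steps. Start with
$e=j+16$. Let $X=\Ti[j\dd e)$ and $k=\lfloor\log|X|\rfloor$. If $j\in\Rs_k$, let
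$p,a,f,\bar f$ refer to its level-$k$ run. Repeatedly apply the first rule that fits.
\begin{enumerate}
\item If $k>\kappa$, extend $e$ to $e+n$ and stop.
\item If $j\notin\Rs_k$, extend $e$ to $\suc_k(j)+2^{k+1}$.
\item If $f<e$, extend $e$ to $f+2^{k+1}$.
\item Extend $e$ to $a+36p$. Then, if $a+36p\le f$, \emph{jump}: an \emph{exponent step}
moves $e$ to $\bar f$, and an \emph{exit step} extends it to $\bar f+p$.
\end{enumerate}
All steps except the exponent steps are \emph{extension steps}. The \emph{prefix} of a step
is the string $X$ at its start, and its \emph{level} is $\lfloor\log|X|\rfloor$.
\end{definition}

\begin{lemma}\label{lm:schedule}
Whenever rule 4 applies, $18p>2^k$. Each application of rules 2--4 increases $k$, so a
schedule has $\Oh(\kappa)$ steps. Outside rule 1, a level-$k$ extension step from $e$ to $e'$
satisfies $e<e'<j+5\cdot2^k$.
\end{lemma}
\begin{proof}
Rules 2 and 3 produce a prefix with length in $[2^{k+1}\dd2^{k+2})$. By the periodicity lemma,
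for $k\le\kappa$, rule 4 applies exactly when $9\per(X)\le2^k$, and then $p=\per(X)$.

If rule 4 is the first rule applied, then $18p>16=2^k$. If it follows rule 2 or 3, then the
previous prefix has period $p$ and level $k-1$. That prefix did not trigger rule 4, so
$9p>2^{k-1}$. In both cases $2^{k+1}<36p\le a+36p-j<37p<5\cdot2^k$. An exit step lengthens the
prefix by at most a $\frac1{36}$ fraction.

It remains to show that rule 4 never follows rule 4. The prefix $X'$ produced by rule 4 does
not have period $p$. However, it has a prefix with period $p$ and length at least $p+|X'|/9$.
Without a jump, this prefix is $X$, because $|X|\ge9p$ and $|X'|<37p$. With a jump, it is $X'$
without its last $p$ symbols, because $|X'|\ge37p$. If $X'$ had a period $p'\le|X'|/9$, this
prefix would have period $\gcd(p,p')$. Then so would $X'$, and $p$ would be a period of $X'$, a
contradiction.
\end{proof}

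The \emph{class} of a step with prefix $X$ is $\Occ(X)$, unless it is an exit step. An exit step
has prefix $H'H^q$, where $H'$ is a proper suffix of the root $H$ and $q\ge36$. Its class
consists of the occurrences of $H'H^q$ followed by a length-$p$ string that is smaller than $H$
(if the run has sign $-$) or larger than $H$ (if it has sign $+$). We denote this class by
$K^-_q$ or $K^+_q$. The class $\Occ(H'H^{36})$ of the preceding exponent step is partitioned, in
suffix order, into
\begin{equation}\label{eq:order}
K^-_{36},\ K^-_{37},\ K^-_{38},\ \ldots\quad\text{followed by}\quad
\ldots,\ K^+_{38},\ K^+_{37},\ K^+_{36}.
\end{equation}

Thus the classes of a schedule occupy nested intervals of $\SA$, and the last step leaves only
$\{j\}$. The prefix determines which rule applies, how far it extends, and whether a jump
follows. By induction, \emph{all positions in the class of a step have the same schedule,
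relative to their starting points, up to that step}. If it is an extension step, they also
extend by the same length.

\subsection{Combinatorial Properties}

\begin{definition}
The \emph{level-$k$ anchors} of $j$ are the following $\Oh(1)$ positions:
\begin{itemize}
\item $j+16$, if $k=4$;
\item $\suc_i(j)+2^{i+1}$, for each $i\in\{k-1,k\}\cap[4\dd\kappa]$ with $j\notin\Rs_i$;
\item for each level $i\in[k-2\dd k]$ with $j\in\Rs_i$, the positions $f+2^{i+1}$, $\bar f$,
and $\bar f+p$ given by the level-$i$ run of $j$, and also $a+36p$ if $18p>2^i$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lm:anchors}
If a level-$k$ extension step of $j$ goes from $e$ to $e'$, then $e$ is a level-$k$ anchor of $j$,
and $e'$ is a level-$k$ anchor or equals $e+n$. For an exit step, $j\in\Rs_k$ and the run being
left is the level-$k$ run of $j$.
\end{lemma}
\begin{proof}
At an exit step, $X$ has period $p$ and $36p\le|X|<2^{k+1}$. So $j\in\Rs_k$ with the same run, and
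both claims hold. For the other steps, the claim about $e'$ follows from the rules and
Lemma~\ref{lm:schedule}. For $e$, consider the preceding step. If there is none, then $k=4$. If it
belongs to rule 2 or 3, its level is $k-1$. If it belongs to rule 4 without a jump, its level is
$k-1$ or $k-2$. If it is an exit step, then $37p\le|X|<2^{k+1}$. Hence $k\ge5$, $9p\le2^{k-1}$, and
$|X|-p\ge2^{k-1}$, so the run is the level-$(k-1)$ run of $j$.
\end{proof}

\begin{lemma}\label{lm:pieces}
The sets $\Cs_k$ can be cut into $\Oh(\mu)$ intervals in total, called \emph{pieces}, such that the
level-$k$ anchors, membership in $\Rs_k$, and the level-$k$ run are constant on each piece of
$\Cs_k$.
\end{lemma}
\begin{proof}
Cut $\Cs_4$ into single positions. For $k>4$, cut the maximal intervals of $\Cs_k$ after each element
of $\Ss_i$, for $i\in\{k-1,k\}\cap[4\dd\kappa]$. By Lemma~\ref{lm:sync}, this makes $\Oh(\mu)$ cuts.
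Next, for each level $i\in[k-2\dd k]$, cut at both ends of each maximal interval of $\Rs_i$. If the run
of such an interval has $18p>2^i$, also cut after each of its positions where the root occurs. An
interval of $\Cs_k$ of length $x$ receives $\Oh(1+x/2^k)$ of these cuts, so \eqref{eq:cover} bounds
their number.
\end{proof}

We now define one table in which every step corresponds to a range.

\paragraph{Entries for extension steps}
For a level $k$, positions $e<e'$, and $\varsigma\in\{0,-,+\}$, define the \emph{record}
\[(k,\ e'-e,\ \varsigma,\ U,\ Y),\qquad\text{where }U=\Ti[e-2^{k+1}\dd e)\text{ and }Y=\Ti[e\dd e').\]
A piece of $\Cs_k$ generates the records with $\varsigma=0$ in which $e$ is one of its anchors and $e'$ is
one of its anchors or $e+n$. If the piece lies in $\Rs_k$, it also generates a \emph{signed} record, with
$e=\bar f$, $e'=\bar f+p$, and $\varsigma$ the sign of its level-$k$ run.

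Each distinct record becomes an entry with weight $|\Occ(UY)|$. Its label is the lexicographic rank of $Y$
among the distinct strings $Y$ in the records. We sort these $\Oh(\mu)$ entries by their first three fields
and then by the reverse of $U$.

\begin{lemma}\label{lm:extension}
Consider a level-$k$ extension step by $d$ symbols, with prefix $X$ and class $K$. Let $\varsigma$ be the sign
of the run for an exit step, and $0$ otherwise. The entries $(k,d,\varsigma,U,Y)$ in which $U$ ends with $X$
form a range $I$. For every string $Y$ of length $d$, the entries of $I$ with last field $Y$ have total weight
$|K\cap\Occ(XY)|$.
\end{lemma}
\begin{proof}
The sorting order makes $I$ a range. For $j\in\Occ(X)$, let $r(j)$ be the record defined by $k$, $\varsigma$,
$e=j+|X|$, and $e'=e+d$. An entry of $I$ equals $r(j)$ for exactly $|\Occ(UY)|$ positions $j$. So it suffices to
show that $r(j)\in I$ if and only if $j\in K$.

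Suppose that $r(j)\in I$. If $\varsigma=0$, then $j\in\Occ(X)=K$. In a signed entry, $Y$ compares with the last
$d$ symbols of $U$ as $\varsigma$ indicates. Here these symbols form $H$, so again $j\in K$.

Suppose that $j\in K$. If $k>\kappa$, let $j^*=j$. Otherwise let $j^*$ be the position corresponding to $j$ in the
leftmost occurrence of $\Ti[j-2^k\dd j+7\cdot2^k)$. By the cover property, $j^*\in\Cs_k$. By
Lemma~\ref{lm:schedule}, this window contains $UY$, so $r(j^*)=r(j)$ and $j^*\in K$. Thus $j^*$ performs the same
step, and by Lemma~\ref{lm:anchors} its piece generates $r(j)$.
\end{proof}

\paragraph{Entries for exponent steps}
Call a run \emph{long} if its span $\lambda$ is at least $36p$. Its \emph{height} is $\lfloor\lambda/p\rfloor$ and
its \emph{shape} is $E=\Ti[f_0-1\dd f]$. The shape determines the root, span, and sign, and exactly $|\Occ(E)|$ runs
have shape $E$. Let $k=\lfloor\log\lambda\rfloor$. Then $|E|\le2^{k+3}$ and $9p\le2^k$, so the run inside the leftmost
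occurrence of $E$ starts in $\Cs_k\cap\Rs_k$. Hence every shape comes from the run of a piece, and there are $\Oh(\mu)$
shapes.

Fix a root $H$. For each sign $\varsigma$, let $Q$ be the set of heights of the long runs with root $H$ and sign
$\varsigma$. If $Q\neq\emptyset$, partition $[36\dd\max Q]$ into \emph{parts}: the singletons of $Q$ and the maximal
intervals disjoint from $Q$. The labels are the pairs $(\varsigma,J)$, where $J$ is a part, ordered as in
\eqref{eq:order}. We create two kinds of entries.
\begin{itemize}
\item A shape $E$ with root $H$, sign $\varsigma$, and span $\lambda$ gives an entry with label
$(\varsigma,\{\lfloor\lambda/p\rfloor\})$, weight $|\Occ(E)|$, and \emph{threshold} $\lambda\bmod p$.
\item A label $(\varsigma,J)$ gives an entry with threshold $p$. Its weight is $|J|$ times the number of long runs with
root $H$, sign $\varsigma$, and height greater than $\max J$. We omit the entry if this is zero.
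\end{itemize}
The entries of each root are appended to the table in the order of their thresholds. There are $\Oh(\mu)$ of them in
total.

\begin{lemma}\label{lm:exponent}
Consider an exponent step with prefix $H'H^{36}$. The entries of $H$ with threshold at least $|H'|$ form a range $I$. For
every label $(\varsigma,J)$ and every $q\in J$, the weight of this label in $I$ is $|J|\cdot|K^\varsigma_q|$. The classes
in \eqref{eq:order} not covered by any label are empty.
\end{lemma}
\begin{proof}
The elements of $K_q^\varsigma$ are the positions $\bar f-qp-|H'|$, taken over the runs with root $H$, sign $\varsigma$,
and span $\lambda\ge qp+|H'|$. These runs either have height greater than $q$, or have height $q$ and
$\lambda\bmod p\ge|H'|$. Runs of the second kind exist only if $J=\{q\}$. A height exceeds $q$ if and only if it exceeds
$\max J$. The claims follow.
\end{proof}

For both kinds of steps, we call $I$ the \emph{range of the step}. Its weight is the size of the class.

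\subsection{The Data Structure}\label{sec:ds}

\paragraph{Definitions}
Let $\mathcal F$ be the family of the ranges of all steps whose class has more than $N$ elements. For each $t$, the
classes of the $t$th steps of the schedules are equal or disjoint. Hence $\sum_{I\in\mathcal F}W(I)=\Oh(n\log n)$, and
$m'=\Oh(\log n+z)=\Oh(\mu)$ in Proposition~\ref{pr:range}.

\paragraph{Components}
\begin{enumerate}
\item The structure of Proposition~\ref{pr:range} for the table and $\mathcal F$.
\item The pieces, with a predecessor structure for each level. A piece stores its anchors, the entries it generates, and
the values $p,f,\bar f$, root identifier, and sign of its run, if it has one.
\item For each triple $(k,d,\varsigma)$, the compact trie of the reversed strings $U$, with weighted ancestor support.
Each node stores its range. Each entry stores its leaf and $\min\Occ(UY)$.
\item For each root, predecessor structures on its thresholds and on its parts. Each label stores $(\varsigma,J)$ and its
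entry with the largest threshold.
\item A dictionary that maps $(k,H,\varsigma)$ to the signed entry of a piece of $\Cs_k$ whose run has root $H$, sign
$\varsigma$, and the largest span among such pieces.
\item For $k\le\kappa$, a partition of $\Cs_{k+1}$ into blocks of at most $2^k$ consecutive positions, with a predecessor
structure. The block starting at $u$ stores $u'=\min\Occ(\Ti[u\dd u+2^{k+3}))$, as in a block tree~\cite{BCG21}.
\item For each length-$16$ substring of $\Ti$, its leftmost occurrence and its interval of $\SA$. These intervals have a
predecessor structure, and each position of $\Cs_4$ points to its own substring.
\end{enumerate}
The first component takes $\Oh(s\mu)$ words. By \eqref{eq:cover} and Lemma~\ref{lm:pieces}, the others take $\Oh(\mu)$
words.

\paragraph{Basic navigation}
The range of a step is found in $\Oh(\log\log n)$ time. For an extension step, it suffices to know one entry of the range,
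since the range then belongs to the highest ancestor of its leaf with string depth at least $|X|$.
\begin{itemize}
\item Suppose that we have a \emph{witness}, meaning a position of the class that lies in $\Cs_k$, where $k$ is the level of
the step. Its piece determines the rule and supplies the entry that the witness generates for this step.
\item An exit step needs no witness. By Lemma~\ref{lm:extension}, some piece of $\Cs_k$ has a run with the given root and sign
and with span at least $|X|$. So the entry in component 5 lies in the range.
\item After the first step of rule 4, applied at level $k$, take any occurrence $j'\in\Cs_k$ of the new prefix. Its piece
tells whether a jump follows, and gives $H$ and $|H'|=(\bar f-j')\bmod p$. Component 4 then gives the range of the exponent
step.
\end{itemize}

\subsection{Implementation of ISA Queries}

\begin{proposition}\label{pr:isa}
Given $j$, we can compute $\ISA[j]$ in $\Oh(bB\Gamma)$ time.
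\end{proposition}
\begin{proof}
Set $j_k=j$ for $k>\kappa$. For $k=\kappa,\ldots,4$, find the block containing $j_{k+1}$ and set $j_k=u'+(j_{k+1}-u)$. By
induction and the cover property,
\[j_k\in\Cs_k\qquad\text{and}\qquad \Ti[j_k\dd j_k+7\cdot2^k)=\Ti[j\dd j+7\cdot2^k).\]
We follow the schedule of $j$ and maintain the number of suffixes preceding the current class. Its initial value is read from
component 7 at $j_4$. Its final value is $\ISA[j]-1$.

For an extension step of level $k$, Lemma~\ref{lm:schedule} shows that $j_k$ is a witness and that its entry has the same string
$Y$ as $j$. We ask a rank query with this entry and add $W_{<y}(I)$. This is correct by Lemma~\ref{lm:extension}.

For the exponent step of a rule 4 applied at level $k$, we first find the class $K^\varsigma_q$ containing $j$. For
$i=k,k+1,\ldots$, we read the level-$i$ run of $j_i$, which has period $p$. If $i>\kappa$, or if this run has
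$\bar f+p\le j_i+2^{i+2}$, then $j$ has the same $q$ and $\varsigma$ as $j_i$. Otherwise $T[j\dd j+2^{i+1})$ has period $p$, so
$j,j_{i+1}\in\Rs_{i+1}$ and we continue. This scan does not pass the level of the exit step, so all scans together visit
$\Oh(\kappa)$ levels.

Next, we find the label $y=(\varsigma,J)$ with $q\in J$. It has positive weight in the range, so its entry with the largest
threshold lies in the range. We ask a rank query with that entry. We add $W_{<y}(I)$, plus $W_y(I)/|J|$ for each element of $J$
that precedes $q$ in the order \eqref{eq:order}. This is correct by Lemma~\ref{lm:exponent}.

Navigation takes $\Oh(\kappa\log\log n)$ time. Let $K_1\supseteq K_2\supseteq\cdots$ be the classes, ending with $\{j\}$. The
$t$th range query has $W=|K_t|$ and $W'\ge|K_{t+1}|$. By Proposition~\ref{pr:range}, the range queries take time
\[\Oh\Big(B\Gamma\sum_t\big(1+\Phi(|K_t|)-\Phi(|K_{t+1}|)\big)\Big)=\Oh((\kappa+b)B\Gamma)=\Oh(bB\Gamma).\qedhere\]
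\end{proof}

\subsection{Implementation of SA Queries}

\begin{proposition}\label{pr:sa}
Given $i$, we can compute $\SA[i]$ in $\Oh(bB\Gamma)$ time.
\end{proposition}
\begin{proof}
We follow the schedule of the unknown position $\SA[i]$. We maintain $|X|$, the rank $r$ of $\SA[i]$ within the current class,
and, outside jumps, a witness. Component 7 gives the initial values. At each step, we ask a select query with $r$ on the range of
the step and subtract $W_{<y}(I)$ from $r$.

For an extension step of level $k$, the query returns an entry with strings $U$ and $Y$. By Lemma~\ref{lm:extension}, the next
class is $\Occ(XY)$. It contains the position $\min\Occ(UY)+|U|-|X|$, taken modulo $n$. This position lies in $\Cs_k$, because
$k>\kappa$ or $|UY|\le2^{k+3}$. As the covers are ascending, it serves for navigation in the next step. After the last step the
class is a singleton, so this position is $\SA[i]$.

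For an exponent step, the query returns a label $(\varsigma,J)$. By Lemma~\ref{lm:exponent}, each class $K_q^\varsigma$ with
$q\in J$ has size $c=W_y(I)/|J|$. So $q$ is the $\lceil r/c\rceil$th element of $J$ in the order \eqref{eq:order}, and the new rank
is $1+(r-1)\bmod c$. This determines the prefix and the sign of the exit step.

The running time is bounded as in Proposition~\ref{pr:isa}.
\end{proof}

\subsection{Construction Algorithm}

\begin{proposition}\label{pr:construction}
The structure of Section~\ref{sec:ds} can be built deterministically from the LZ77 parsing in $\Oh(\delta\log^7n)$ time.
\end{proposition}
\begin{proof}
Within this time, we compute the covers, the sets of Lemma~\ref{lm:sync}, and the structures of Propositions~\ref{pr:index}
and~\ref{pr:old}. The remaining stages take $\Oh(\mu\log^5n)$ time.
\begin{enumerate}
\item \emph{Runs.} For each level $i\in[k-2\dd k]$, cut $\Cs_k$ into blocks of at most $\tau_i$ positions. By \eqref{eq:cover}, there
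are $\Oh(\mu)$ blocks overall. The length-$(3\tau_i-1)$ windows starting in one block share a fragment of length $2\tau_i$. A window
starting in $\Rs_i$ has the same shortest period as this fragment. So one period query and two LCE queries give the intersection of
the block with $\Rs_i$, together with its run.
\item \emph{Roots.} Let $V_1,V_2,\ldots$ be the length-$p$ prefixes of these runs, sorted by nonincreasing length. Apply
Proposition~\ref{pr:index} to $T\cdot V_1^3T[n]\cdot V_2^3T[n]\cdots$, which has a parsing of size $\Oh(\mu)$. The rightmost occurrence
of $V_t^2$ lies in some $V_{t'}^3$ with $t'\ge t$. Since $|V_{t'}|\le|V_t|$ and $V_t$ is primitive, the periodicity lemma shows that
$V_{t'}$ is a rotation of $V_t$. Conversely, $V_t^2$ occurs in the cube of every rotation. So $V_{t'}$ is the last rotation of $V_t$ in
the list, and we choose it as the root. The position of the occurrence gives its alignment with the run, and hence $\bar f$.
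\item \emph{Pieces.} All cuts in Lemma~\ref{lm:pieces} are now known. For $j\notin\Rs_i$, we evaluate $\suc_i(j)-j$ at the leftmost
occurrence of $\Ti[j\dd j+2^i)$, which lies inside $\Cs_i$.
\item \emph{Entries.} We sort the records and shapes, remove duplicates, and build the tries using LCE and random access queries. Weights
and leftmost occurrences come from Proposition~\ref{pr:index}; they are trivial for strings containing $T[n]$. This completes the table
and components 2--7.
\item \emph{The family $\mathcal F$.} A class with more than $N$ elements contains $\SA[i]$ for some multiple $i$ of $N$. We compute these
at most $n/N\le z$ positions. For each, we list the ranges of its schedule as in Proposition~\ref{pr:isa}, which requires no range
queries. We keep the ranges of weight greater than $N$ and apply Proposition~\ref{pr:range}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Summary}
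For $s\le\Lambda$, the bound $b=\Oh(\Lambda+\log\log n)$ gives
$bB\Gamma=b\lceil b/s\rceil B^2=\Oh(\frac1s\Lambda^2\log^\epsilon n)$. Theorem~\ref{th:main} now follows from the space bound in
Section~\ref{sec:ds} and Propositions~\ref{pr:isa}, \ref{pr:sa}, and~\ref{pr:construction}.

\section{Lower Bounds}\label{sec:lower}

\subsection{Preliminaries}

For $T\in[0\dd2^h)^n$, let $\bin(T)$ replace each symbol with bits $c_1\cdots c_h$ by the codeword $110\,c_10\,c_20\cdots c_h0$.

\begin{lemma}\label{lm:binary}
An $\SA$ (resp.\ $\ISA$) query on $T$ reduces to one such query on $\bin(T)$. If $\delta(T)\le\Delta$ and $h=\Oh(\log\Delta)$, then
$\delta(\bin(T))=\Oh(\Delta)$.
\end{lemma}
\begin{proof}
The string $11$ occurs exactly at the starts of codewords. So the suffixes starting there are the $n$ largest ones, and they are ordered as in
$T$. For $\ell\le\log\Delta$, there are at most $\Delta$ binary strings of length $\ell$. For larger $\ell$, a length-$\ell$ substring is
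determined by one of $\Oh(h)$ offsets and a substring of $T$ of length $\min(n,\lceil\ell/(2h+3)\rceil+1)$. This leaves
$\Oh(\Delta(\ell+h))=\Oh(\Delta\ell)$ possibilities.
\end{proof}

\subsection{A Hard Problem on Expander Walks}

Let $R$ be a large integer, $m=R^2$, $L=\lceil\log m\rceil$, and $V=\lfloor R/L\rfloor$. We fix two objects.
\begin{itemize}
\item A $D$-regular multigraph on $[1\dd m]$, with $D$ constant, whose normalized adjacency matrix $G$ has all nontrivial eigenvalues in
$[-\frac16,\frac16]$. A constant power of the Margulis expander suffices~\cite{HLW06}. Let $v[i]$ be the $i$th neighbor of $v$.
\item A binary matrix $M$, indexed by $[0\dd R)^2$, with no $L\times L$ submatrix in which every row is constant. A random matrix violates this
with probability at most $\binom RL^2(2^{1-L})^L\le2^L/(L!)^2<1$.
\end{itemize}
A \emph{route} $q$ consists of a vertex $v_L$ and pairs $(i_k,\beta_k)\in[1\dd D]\times\{0,1\}$ for $k\in[1\dd L]$. It defines the walk
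$v_{k-1}=v_k[i_k]$ and the linear form
\[\Sigma_q(x)=\textstyle\sum_{k=1}^L\beta_k\,x_{k,v_k}.\]
In the \emph{walk problem}, the input is $x\in[0\dd V)^{[1\dd L]\times[1\dd m]}$. A query consists of a route $q$ and a row $u\in[0\dd R)$, and its
answer is the bit $M[u][\Sigma_q(x)]$.

\begin{lemma}\label{lm:rank}
If a set contains at least a $(3/4)^L$ fraction of all routes, then its forms span a space of dimension at least $mL/9$.
\end{lemma}
\begin{proof}
Suppose that the dimension is smaller. Then there is a set $P$ of fewer than $mL/9$ coordinates such that each form in the span is determined by its
coefficients on $P$. Fix a walk, and let $c$ be the number of indices $k$ with $(k,v_k)\in P$. Different vectors $\beta$ give different forms with
coefficients in $\{0,1\}$. So at most $2^c$ of the $2^L$ routes with this walk belong to the set.

Let $F_k$ be the diagonal matrix whose entry at $v$ is $1$ if $(k,v)\in P$, and $\frac12$ otherwise. Let $\mathbf u$ be the unit vector with equal
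positive coordinates. The density of the set is at most
\[\mathbb E[2^{c-L}]=\mathbf u^{\top}(F_LG)(F_{L-1}G)\cdots(F_1G)\mathbf u\le\textstyle\prod_k\|F_kG\|,\]
where the norm is the spectral norm. Let $\gamma_k$ be the fraction of vertices $v$ with $(k,v)\in P$. Then
\[\|F_kG\|\le\|F_k\mathbf u\|+\|G-\mathbf u\mathbf u^{\top}\|\le\tfrac12\sqrt{1+3\gamma_k}+\tfrac16.\]
The mean of the $\gamma_k$ is below $\frac19$. By the AM--GM inequality and concavity, the product is at most $(1/\sqrt3+1/6)^L<(3/4)^L$, a
contradiction.
\end{proof}

\begin{proposition}\label{pr:walk}
A deterministic structure for the walk problem with $S=\Oh(\rho mL)$ cells of $\Oh(\log m)$ bits needs $t=\Omega(L/\log(2\rho))$ probes.
\end{proposition}
\begin{proof}
Let $S'=\lfloor\eta mL\rfloor$ for a small constant $\eta>0$. We may assume that $\rho\le m$, $S\ge S'$, and $t\le S'/2$. A set of cells \emph{resolves} a
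query if the query probes no other cell. A random set of $S'$ cells resolves a given query with probability at least $(S'/2S)^t$. We show that
$(S'/2S)^t<(4/5)^L$, which implies the claim.

Suppose not. For each input, choose $S'$ cells that resolve at least a $(4/5)^L$ fraction of the queries. Their addresses and contents take
$\Oh(\eta mL\log m)$ bits. For small $\eta$, this is at most $\frac1{20}mL\log V$. Hence a set $Z$ of at least $V^{19mL/20}$ inputs share these addresses and
contents. All inputs in $Z$ have the same resolved queries, with the same answers.

Call a route $q$ \emph{narrow} if $\Sigma_q$ takes fewer than $L$ values on $Z$. Suppose that at least a $(3/4)^L$ fraction of the routes are narrow. By
Lemma~\ref{lm:rank}, their forms include $d\ge mL/9$ independent ones. The values of these forms and of $mL-d$ suitable coordinates determine $x$. Since
$L\le\sqrt V$, we get
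\[|Z|\le L^dV^{mL-d}\le V^{17mL/18}<V^{19mL/20},\]
which is impossible.

If $q$ is not narrow and $(q,u)$ is resolved, then row $u$ of $M$ is constant on the at least $L$ columns $\Sigma_q(Z)$. This holds for fewer than $L$ rows. So
the fraction of resolved queries is less than $(3/4)^L+L/R<(4/5)^L$, a contradiction.
\end{proof}

\subsection{The Logarithmic Lower Bound}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
We encode an input $x$ of the walk problem as a text. For every $v$, let $A_{0,v}$ be the symbol $2$ followed by the rows of $M$, each written backwards. Assign a
distinct symbol $\langle v,i,\beta\rangle\in[3\dd3+2Dm)$ to each triple. For $k\in[1\dd L]$, writing $\ell=\ell_{k-1}$, define
\[A_{k,v}=\prod_{i=1}^D\prod_{\beta=0}^1
0^{\ell+\beta x_{k,v}}\;A_{k-1,v[i]}\;0^{\ell}\;\langle v,i,\beta\rangle\;0^{2\ell-\beta x_{k,v}}.\]
Here $\ell_0=m+1$ and $\ell_k=2D(5\ell_{k-1}+1)$ are the lengths of the strings $A_{k,v}$. They depend on neither $v$ nor $x$. Let $T=A_{L,1}\cdots A_{L,m}$. Its
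length is $m^{\Theta(1)}$.

\emph{Compressibility.} For $k<L$, the text consists of copies of the strings $A_{k,v}$ and of triple symbols, separated by at least $\ell_k$ zeros. Given
$\ell\le\ell_{L-1}$, take the least $k$ with $\ell\le\ell_k$. Every length-$\ell$ substring occurs in $0^\ell Y0^\ell$, where $Y$ is some $A_{k,v}$ or a triple symbol.
This gives $\Oh(m\ell)$ substrings: for $k>0$ we have $\ell_k=\Oh(\ell)$, and for $k=0$ all the $A_{0,v}$ are equal. For $\ell>\ell_{L-1}$ we have $|T|=\Oh(m\ell)$. Thus
$\delta(T)=\Oh(m)$, and $\delta(\bin(T))=\Oh(m)$ by Lemma~\ref{lm:binary}.

The displayed rules give a grammar of size $\Oh(mL)$ for $\bin(T)$. Indeed, the codewords need size $\Oh(m\log m)$. Every block of zeros is a concatenation of two of the
strings $0^{\ell_k}$, $0^{2\ell_k-R}$, and $0^0,\ldots,0^R$, and these need size $\Oh(R+L^2)$ in total. So the assumed structure for $\bin(T)$ has $\Oh(\rho mL)$ cells.

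\emph{Queries.} The copies of $A_{0,v}$ in $T$ correspond bijectively to routes. The copy for $q$ starts at $\pi_q+\Sigma_q(x)$, where $\pi_q$ does not depend on $x$. Therefore
\[T[\pi_q+(u+1)R]=M[u][\Sigma_q(x)],\]
and one random access query on $\bin(T)$ answers $(q,u)$. One $\ISA$ query does too. A position holds $0$ exactly when its rank is at most the number of zeros, and this number
does not depend on $x$.

For $\SA$, consider the suffixes of $T$ that begin with $2$; there is one per route. Suppose that two routes first differ in their triples $\langle v_k,i_k,\beta_k\rangle$ at
index $k$, counting from $k=1$. Their suffixes agree up to the end of the enclosing copy of $A_{k-1,v_{k-1}}$. Both continue with $0^{\ell_{k-1}}$ and then with their $k$th
triples. So the rank of the suffix for $q$ does not depend on $x$. One $\SA$ query at this rank returns $\pi_q+\Sigma_q(x)$, which determines the answer.

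In all three cases, Proposition~\ref{pr:walk} gives the bound, since $L=\Theta(\log|\bin(T)|)$.
\end{proof}

\subsection{Reduction from Weighted Range Counting}

\begin{proof}[Proof of Theorem~\ref{th:reduction}]
We may assume that no two points share a coordinate. By inclusion--exclusion, it suffices to sum the weights of the points $(x',y')$ with $x'\ge x$ and $y'\le y$. By splitting the
weights into $\Oh(1)$ digits, we may assume that they are less than $V=\lfloor\sqrt m\rfloor$.

Let $L=\lceil\log m\rceil$ and $\nu=\lceil m/L\rceil$. Cut the plane into $L$ vertical and $L$ horizontal slabs of at most $\nu$ points each, and tabulate the answers at the grid
corners. A query becomes one table lookup and one query in each of two slabs. After predecessor searches, we are left with $2L$ instances, each with at most $\nu$ points in
$[1\dd\nu]^2$. We place them in one text at geometrically increasing scales.

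\emph{The text.} For $k\in[1\dd2L]$, let $\ell_k=2^k\nu$ and
\[E_k(x,y,c)=0^{\ell_k}\,4^x\,0^{\ell_k}\,3^y\,c\,0^{\ell_k}.\]
Let $G_k$ concatenate the strings $E_k(x,y,1)$ over the points of instance $k$, in order of increasing weight. For each $k$ and each $v\in[1\dd V)$, take the suffix of $G_k$ formed by
the points of weight at least $v$. Let $F$ be the concatenation of these suffixes. Each point appears in $F$ as many times as its weight. Finally, let
\[P_k=\prod_{y=0}^{\nu}E_k(\nu,y,2),\qquad P=P_1\cdots P_{2L},\qquad Z=|F|+1,\qquad T=FP^Z.\]
The length $n$ of $T$ is $m^{\Oh(1)}$.

\emph{Compressibility.} Every substring of $T$ has an occurrence starting in the prefix $FP$. This prefix consists of $\Oh(LV)=\Oh(\nu)$ parts, each a substring of some $G_k$ or $P_k$.
We count the length-$\ell$ substrings in three groups.
\begin{itemize}
\item Those crossing the end of a part number $\Oh(\nu\ell)$.
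\item Those inside a part with $\ell_k<\ell$ number at most $\sum_{k:\ell_k<\ell}(|G_k|+|P_k|)=\Oh(\nu\ell)$.
\item The others occur in $0^\ell Y0^\ell$, where $Y$ is $4^x$, $3^y1$, or $3^y2$. There are $\Oh(\nu)$ choices of $Y$, and each gives $\Oh(\ell)$ distinct substrings.
\end{itemize}
So $\delta(T)=\Oh(\nu)$. By Lemma~\ref{lm:binary}, the assumed structure for $\bin(T)$ takes $\Oh(\nu\log m)=\Oh(m)$ words.

\emph{Queries.} For $x\in[1\dd\nu]$ and $y\in[0\dd\nu]$, let $\Delta(k,x,y)$ be the number of suffixes of $T$ that start in $F$ and are larger than $Q=4^x0^{\ell_k}3^y2$. The difference
$\Delta(k,x,0)-\Delta(k,x,y)$ counts the suffixes beginning with $4^x0^{\ell_k}3^{y'}1$ for $y'\in[1\dd y]$. This is the answer to the query $(x,y)$ in instance $k$.

It remains to compute $\Delta=\Delta(k,x,y)$. The string $Q$ occurs once in each copy of $P$ and nowhere else. Every suffix that starts in $P^Z$ with the symbol $4$ begins with a string of
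this form, and these strings are ordered by $(x,-k,y)$. Let $h$ be the number of triples larger than that of $Q$; it is computed in constant time. Among the occurrences of $Q$, a later one
starts a prefix of the suffix at an earlier one. So the occurrence in the $c$th copy of $P$ has rank
\[n-\Delta-Zh-(c-1).\]
One $\ISA$ query with $c=1$ reveals $\Delta$. Alternatively, $\SA[n-Zh-|F|]$ lies in copy $c=|F|-\Delta+1\in[1\dd Z]$, which also reveals $\Delta$.
\end{proof}

\end{document}
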